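# The minimal volume of stable surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stable surface satisfies $K^2\ge 1/48983$, with equality only for the surface of Alexeev and Liu. We also prove Kollár's conjecture that a log canonical surface pair of general type with standard coefficients has volume at least $1/(42\cdot43)^2$, and we determine the equality case. As a consequence we find the minimal volume of threefold pairs with standard coefficients and positive geometric genus.

## 1. Introduction

We work over $\mathbb C$. A *stable surface* is a connected projective semi-log canonical surface with ample canonical class. The *standard coefficients* are the numbers $1-1/n$ with $n\in\{1,2,\dots,\infty\}$.

Alexeev [A] proved that the volumes of log canonical (lc) surface pairs of general type with standard coefficients satisfy the descending chain condition. Hence they have a positive minimum, as do the volumes of stable surfaces. Both minima have conjectural values.

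* Kollár [K] proposed that the extremal pair with standard coefficients is
$$\Big(\mathbb P^2,\ \tfrac12L_1+\tfrac23L_2+\tfrac67L_3+\tfrac{42}{43}L_4\Big),\tag{1.1}$$
where the $L_i$ are general lines. Its volume is $1/1806^2$.
* Alexeev and W. Liu [AL] constructed a klt stable surface with $K^2=1/48983$, which Totaro [T] described as a weighted hypersurface. This value is conjectured to be minimal. See [T], and [LSh] for a recent statement of the problem.

The best known general lower bound in either problem is that of Alexeev and Mori [AM], of order $10^{-3\cdot10^{10}}$. Sharp bounds were known for special classes:

| Class | Minimum | Reference |
|---|---|---|
| normal stable surfaces with $p_g>0$ | $1/143$ | W. Liu [L] |
| pairs with standard coefficients and $p_g>0$ | $1/168$ | W. Liu [L] |
| stable pairs with nonzero reduced boundary | $1/462$ | J. Liu–Shokurov [LS] |
| normal stable surfaces that are not klt | $1/825$ | J. Liu–W. Liu [LL1] |
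| stable surfaces of Picard number one | $1/6351$ | J. Liu–W. Liu [LL2] |

We prove both conjectures, together with uniqueness of the extremal examples.

**Theorem A.** *Every stable surface $X$ satisfies*
$$K_X^2\ge\frac1{48983}.$$
*Equality holds if and only if $X$ is isomorphic to*
$$X_{438}=\{z_3^2=z_2^3+z_0^{21}z_1z_2+z_0z_1^7\}\subset\mathbb P(11,61,146,219).$$
*The same lower bound holds for $\operatorname{vol}(K_X+B)$ if $(X,B)$ is a projective lc surface pair with $B$ reduced or zero and $K_X+B$ big.*

**Theorem B.** *Let $(X,B)$ be a projective lc surface pair with standard coefficients and $K_X+B$ big. Then*
$$\operatorname{vol}(K_X+B)\ge\frac1{1806^2}=\frac1{3261636}.$$
*Equality holds if and only if the log canonical model of $(X,B)$ is the pair (1.1).*

Theorem B yields the three-dimensional analogue of the bound $1/168$ in [L].

**Theorem C.** *Let $(X,B)$ be a projective lc threefold pair with standard coefficients, with $K_X+B$ big and $H^0(X,K_X+\lfloor B\rfloor)\neq0$. Then $\operatorname{vol}(K_X+B)\ge 1/(8\cdot1806^2)$, and this is sharp.*

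**Method.** Let $N$ be the *first* degree in which there is a nonzero log pluricanonical form. Taking its $N$-th root gives a cover with positive geometric genus, which is the setting of [L]. The volume downstairs is at least $w/(N(N+1)^2)$, where $w$ is a log volume of the cover.

The minimality of $N$ forces all holomorphic two-forms on the cover into a single eigenspace of the covering group. Hodge theory then gives $N\le66$. When $B=0$ and the volume is small, an equivariant Euler characteristic argument improves this to $N\le22$. So small volume downstairs forces $w$ to be small, and we show that the cover is then birational to a K3 surface carrying a very restricted tree of $(-2)$-curves.

Several ingredients have precedents. The analysis of curve configurations in Section 4 follows the approach of [L]. Bounding the order of an automorphism by its action on transcendental cohomology is classical; see [N]. K3 surfaces with an automorphism of order $11$ appear in the equality case of [LL1]. The use of adjunction in Section 8 goes back to [K].

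## 2. Preliminaries

We use the standard minimal model theory of surfaces [KM]. By the Zariski decomposition, $\operatorname{vol}(Q)\ge Q^2$ for every effective $\mathbb Q$-divisor $Q$ on a smooth projective surface. We quote two results.

**(F1)** ([TZ]; [L, Theorem 1.2].) Let $(Y,\Sigma)$ be a projective lc surface pair with $\Sigma$ reduced and $K_Y+\Sigma$ big. If $p=h^0(K_Y+\Sigma)\ge2$, then $\operatorname{vol}(K_Y+\Sigma)\ge p-3+4/(p+1)$. In particular, the volume is at least $1$ if $p\ge3$.

**(F2)** ([LS, Theorem 1.4]; [LL1, Theorem 1.1].) Let $(X,B)$ be a projective lc surface pair with $K_X+B$ ample. If $B$ is reduced and nonzero, then $(K_X+B)^2\ge1/462$. If $B=0$ and $X$ is not klt, then $K_X^2\ge1/825$.

**Lemma 2.1.** *Let $P\le P'$ be nef $\mathbb Q$-divisors on a normal projective surface, with $P'$ big. Then $P^2\le P'^2$, with equality only if $P=P'$.*

*Proof.* We have $P'^2-P^2=(P'-P)\cdot P'+(P'-P)\cdot P$, and both terms are nonnegative. If both vanish, then $(P'-P)^2=0$, so $P'-P\equiv0$ by the Hodge index theorem. An effective numerically trivial divisor is zero. ∎

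For a nonzero rational $m$-canonical form $\sigma$ and a prime divisor $E$ on a normal birational model, put
$$A_E(\sigma)=m+\operatorname{ord}_E(\sigma)\in\mathbb Z .$$
This is additive under products of forms. If $F$ lies over $E$ in a finite cover with ramification index $r$, the Hurwitz formula gives $A_F(\sigma)=rA_E(\sigma)$.

Let $B=\sum_E(1-1/n_E)E$ have standard coefficients, and put $R_m=H^0(X,mK_X+\lfloor mB\rfloor)$. Then
$$\sigma\in R_m\iff A_E(\sigma)\ge m/n_E\ \text{ for every prime divisor }E\subset X.\tag{2.1}$$
A nonzero $s\in R_N$ defines an effective $\mathbb Q$-divisor
$$D=B+\frac1N\operatorname{div}(s)=\sum_E d_EE\sim_{\mathbb Q}K_X+B,\qquad d_E=\frac{A_E(s)}N-\frac1{n_E}.\tag{2.2}$$
If $d_E>0$, then $n_EA_E(s)\ge N+1$ by integrality. Therefore
$$d_E>0\ \Longrightarrow\ d_E\ge\frac1{N+1}\cdot\frac{A_E(s)}N.\tag{2.3}$$

## 3. The root of the first pluricanonical form

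In Sections 3 and 4, $(X,B)$ is a projective **klt** surface pair with standard coefficients and $K_X+B$ **ample**. Put $v=(K_X+B)^2$. Let $N$ be the **least** positive integer with $R_N\ne0$. Fix $0\neq s\in R_N$, and define $D$ by (2.2).

### 3.1. The cover

Write $s=f\theta^N$, with $\theta$ a rational two-form and $f\in\mathbb C(X)$. If $f$ were a $p$-th power for a prime $p\mid N$, then a $p$-th root of $s$ would lie in $R_{N/p}$. So $L=\mathbb C(X)(f^{1/N})$ is a cyclic extension of degree $N$.

Let $G=\langle g\rangle$ be its Galois group, and put $\omega=f^{1/N}\theta$. Then $\omega^N=s$ and $g^*\omega=\zeta\omega$, where $\zeta$ is a primitive $N$-th root of unity. For a complex representation $H$ of $G$, let $H_{(j)}$ denote the $\zeta^j$-eigenspace of $g^*$, where $j\in\mathbb Z/N$.

Let $\pi:\hat X\to X$ be the normalization of $X$ in $L$, and let $V=\pi^{-1}(X\setminus\operatorname{Supp}D)$. Starting from the minimal resolution of $\hat X$, blow up equivariantly over $\operatorname{Supp}D$ until the reduced preimage $\Sigma$ of $\operatorname{Supp}D$ has simple normal crossings. Call the resulting surface $Y$.

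Let $Z\subset Y$ be the reduced exceptional curve over $V$. It is disjoint from $\Sigma$. Let $M$ be the pullback of $D$ to $Y$. Then $M$ is nef and big, its support $\Sigma$ is connected, and
$$M^2=Nv.$$
Call a component of $\Sigma$ *essential* if it is not contracted in $\hat X$. For a divisor $F$ over $\hat X$, write $A(F)=A_F(\omega)$.

**Lemma 3.1.**

1. *The form $\omega$ is holomorphic on $Y$ and has no zeros outside $\Sigma$. The surface $V$ has at most Du Val singularities.*
2. *If an essential component $F$ lies over $E\subset X$, then*
$$\operatorname{mult}_FM=A(F)\Big(1-\frac N{n_EA_E(s)}\Big)\ge\frac{A(F)}{N+1}.$$
3. *If $B=0$, no nontrivial element of $G$ fixes a curve of $V$ pointwise.*

*Proof.* Let $F$ be a divisor over $\hat X$, and let $E$ be the divisor over $X$ below it. Since $\operatorname{ord}_Ef\equiv A_E(s)\pmod N$, the ramification index $r$ is the denominator of $A_E(s)/N$ in lowest terms. Moreover $A(F)=rA_E(s)/N$.

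If $a(E;X,B)$ denotes the log discrepancy, then
$$A_E(s)/N=a(E;X,B)+\operatorname{ord}_ED>0.$$
Hence $A(F)\ge1$, that is, $\omega$ is holomorphic along $F$.

If $E\subset X$ is not a component of $D$, then $A_E(s)/N=1/n_E$. So $r=n_E$ and $A(F)=1$. This proves (3). It also shows that $\omega$ generates the canonical sheaf of $V$. Thus $V$ has canonical singularities and its minimal resolution is crepant, which proves (1).

Finally, (2) follows from $\operatorname{mult}_FM=rd_E$ and (2.3). ∎

Put
$$w=\operatorname{vol}(K_Y+\Sigma).$$
By Lemma 3.1, $\operatorname{div}(\omega)+\Sigma=\sum_{F\subset\Sigma}A(F)F$. This divisor has the same support as $M$, so $w>0$. Its pushforward to $\hat X$ is at most $(N+1)\pi^*D$. Volume does not decrease under birational pushforward, so
$$\boxed{\,v\ge\frac{w}{N(N+1)^2}\,}\tag{3.1}$$

We will also use the following comparison. It is the negativity lemma [KM, Lemma 3.39], applied to $M-P$ over $\hat X$:
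$$\begin{gathered}\text{if $P$ is nef, supported on $\Sigma$, and $\operatorname{mult}_FP\le\operatorname{mult}_FM$}\\ \text{for all essential $F$, then $P\le M$.}\end{gathered}\tag{3.2}$$

Let $\mu:Y\to S$ be the smooth minimal model. It is unique since $p_g(Y)>0$, so $G$ acts on $S$. The $\mu$-exceptional curves are zeros of $\omega$ and hence lie in $\Sigma$. Thus $C=\mu(\Sigma)$ is a connected $G$-invariant curve, and
$$S\setminus C\cong Y\setminus\Sigma.$$
The curve $C$ supports the nef and big divisor $\mu_*M$. We regard $Z$ also as a curve on $S$.

Suppose that $Q\ge0$ is supported on $C$ and that $(S,Q)$ is lc. Then $K_Y+\Sigma\ge\mu^*(K_S+Q)$, and so
$$w\ge(K_S+Q)^2.\tag{3.3}$$

### 3.2. Consequences of the minimality of $N$

**Proposition 3.2.**

1. $H^0(Y,K_Y)_{(j)}=0$ *for* $j\ne1$.
2. $H^0(Y,K_Y+\Sigma+Z)_{(j)}=0$ *for* $j\ne0,1$.

*Proof.* Suppose that $\eta\neq0$ lies in one of these spaces. Write $j\equiv1-m$ with $1\le m\le N-1$. In case (2) we have $m\ge2$. The $m$-canonical form $\sigma=\eta\,\omega^{m-1}$ is $G$-invariant, so it descends to $X$.

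Let $E\subset X$ be a prime divisor, and let $F\subset Y$ lie over it with ramification index $r$. Then
$$A_E(\sigma)=\frac{A_F(\eta)}r+(m-1)d_E+\frac{m-1}{n_E}.$$
The first two terms are nonnegative, and at least one of them is positive. Indeed, if $\eta$ is holomorphic along $F$, then $A_F(\eta)>0$. Otherwise we are in case (2), and $F\subset\Sigma$ because $F$ is not exceptional. Then $(m-1)d_E>0$.

So the integer $n_EA_E(\sigma)$ exceeds $m-1$, and is therefore at least $m$. By (2.1), $\sigma\in R_m$. This contradicts the minimality of $N$. ∎

Write $p_g\ge1$, $q$, $b_2$ and $\rho$ for the invariants of $S$, and $\varphi$ for Euler's function.

**Corollary 3.3.** *We have*
$$\varphi(N)\,p_g\le b_2-\rho\le b_2-1\le 9+12p_g-8q.\tag{3.4}$$
*In particular, $N\le66$.*

*Proof.* The orthogonal complement of the Néron–Severi group in $H^2(S,\mathbb Q)$ is a rational representation of $G$. By Proposition 3.2(1), the eigenvalue $\zeta$ occurs in it at least $p_g$ times. So does each Galois conjugate of $\zeta$. This gives the first inequality.

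Noether's formula reads $b_2=10+12p_g-8q-K_S^2$, and $K_S^2\ge0$. This gives the last inequality. Thus $\varphi(N)\le21$, which implies $N\le66$. ∎

We will also use that $\varphi(N)\le7,\ 11,\ 14$ imply $N\le18,\ 30,\ 42$, respectively.

## 4. Covers of small log volume

Consider a tree of smooth rational curves that is not a chain. An *arm* is a maximal chain that starts at an end of the tree and contains no branching component. The tree has *type* $(\nu_1,\dots,\nu_\ell)$ if it has $\ell$ arms, with $\nu_1-1,\dots,\nu_\ell-1$ components.

**Proposition 4.1.** *Suppose that $w<1/4$. Then $S$ is a K3 surface, and $C$ is a simple normal crossing tree of $(-2)$-curves of type $(\nu_1,\dots,\nu_\ell)$ with $\ell\in\{3,4\}$. Moreover,*
$$w\ge\delta:=\ell-2-\sum_i\frac1{\nu_i}>0,\qquad \operatorname{rank}C\ge1+\sum_i(\nu_i-1),$$
*where $\operatorname{rank}C$ is the dimension of the span of the components of $C$ in $H^2(S,\mathbb Q)$.*

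*Proof.* We apply (3.3) repeatedly.

*Step 1: $K_S=0$, and all components of $C$ have arithmetic genus at most $1$.* Let $R$ be a component of $C$, and let $e$ be its largest multiplicity at a point. For $0<\lambda\le1/e$ the pair $(S,\lambda R)$ is lc. Since $K_S$ is nef, (3.3) and adjunction give
$$w\ge(2\lambda-\lambda^2)K_S\cdot R+\lambda^2\big(2p_a(R)-2\big).$$
If $p_a(R)\ge2$, take $\lambda=1/e$. Using $p_a(R)\ge e(e-1)/2$, we get
$$w\ge\frac{\max\{2,\ e(e-1)-2\}}{e^2}\ge\frac49.$$
So $p_a(R)\le1$ and $e\le2$. If $K_S\cdot R\ge1$, then $\lambda=1/3$ gives $w\ge1/3$.

Hence $K_S\cdot\mu_*M=0$. By the Hodge index theorem, the effective nef divisor $K_S$ is zero. So $S$ is a K3 or abelian surface.

*Step 2: no connected reduced subcurve of $C$ has positive arithmetic genus.* Otherwise choose a minimal one, $\Phi$. We first identify it.

If $\Phi$ is irreducible, it has Kodaira type $\mathrm I_0$, $\mathrm I_1$ or $\mathrm{II}$. If not, its components are $(-2)$-curves. Suppose two of them have intersection number at least $2$. Then $\Phi$ is their union. The intersection number equals $2$, since otherwise $Q=\Phi/2$ gives $w\ge1/2$. So $\Phi$ has type $\mathrm I_2$ or $\mathrm{III}$. In the remaining case, $\Phi^2\ge0$ forces the dual graph to contain a cycle. By minimality $\Phi$ has type $\mathrm I_n$ with $n\ge3$, or type $\mathrm{IV}$.

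In all cases $\Phi$ is nef and orthogonal to its own components. Its lc threshold is $1,\frac56,\frac34,\frac23$ for the types $\mathrm I_n,\mathrm{II},\mathrm{III},\mathrm{IV}$, respectively. Since $\Phi\cdot\mu_*M>0$, some component $R$ of $C$ has $k=\Phi\cdot R>0$. Choose $Q$ as follows. In the last row, $\Phi=\Phi_1+\Phi_2+\Phi_3$ and $R$ meets $\Phi_1$.

| Case | $Q$ | $Q^2$ |
|---|---|---|
| $p_a(R)=1$ | $\frac13\Phi+\frac5{12}R$ | $5k/18$ |
| $p_a(R)=0$, $k\ge2$ | $\frac12\Phi+\frac14R$ | $k/4-1/8$ |
| $p_a(R)=0$, $k=1$, $\Phi$ not of type IV | $\frac34\Phi+\frac38R$ | $9/32$ |
| $p_a(R)=0$, $k=1$, $\Phi$ of type IV | $\frac18(6\Phi_1+5\Phi_2+5\Phi_3+3R)$ | $1/4$ |

Each pair $(S,Q)$ is lc. In the first two rows, $Q$ is a convex combination of $\frac23\Phi$ with $\frac56R$ and with $R$, respectively. In the last two rows, $R$ meets $\Phi$ transversally at a smooth point. In the last row, the coefficients at the triple point sum to $2$. Every row gives $w\ge1/4$, a contradiction.

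*Step 3: the tree.* By Step 2, $C$ is a simple normal crossing tree of smooth rational curves. In particular, $S$ is a K3 surface. Since $C$ supports a big divisor, it is not a chain.

Define $Q$ by giving the $k$-th curve from the end of the $i$-th arm the coefficient $k/\nu_i$, and all other components of $C$ the coefficient $1$. Then $(S,Q)$ is lc, and $Q$ is orthogonal to every curve in an arm. Summing $Q\cdot R$ over the remaining components, which form a tree, gives
$$Q^2=-2+\sum_i(1-1/\nu_i)=\delta.$$
So $w\ge\delta$, and this excludes $\ell\ge5$.

If $\ell=4$, then $\delta>0$ unless all $\nu_i=2$. In that case $C$ is an extended Dynkin diagram of type $\widetilde D$, which is negative semidefinite. This is impossible.

If $\ell=3$, then $Q$ and the arms span the same space as the components of $C$. The arms are negative definite and $C$ supports a big divisor, so again $\delta>0$.

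Finally, $Q$ and the curves in the arms are linearly independent, which gives the rank bound. ∎

From now on, $Q$ denotes the divisor of Step 3. If $\ell=3$, we write $C_0$ for the branching component. In that case $Q$ is nef, because $Q\cdot C_0=\delta$.

The following facts about positive values of $\delta$ are elementary.

* If $\ell=4$, then $\delta\ge1/6$ and $\sum(\nu_i-1)\ge5$.
* If $\ell=3$, then $\sum\nu_i\ge10$ and $\delta\ge1/42$, with $\delta=1/42$ only for the type $(2,3,7)$.
* If $\delta<1/12$, the type is either $(2,4,5)$, with $\delta=1/20$, or $(2,3,\nu)$, with $\nu\ge7$ and $\delta=1/6-1/\nu$.

In particular, $w\ge1/42$ in all cases.

Suppose now that $C$ has type $(2,3,7)$, and let $O$ be the end of its long arm. Then $C-O$ supports a divisor $\Phi$ of Kodaira type $\mathrm{II}^*$. Its coefficient is $6$ on $C_0$ and at most $5$ elsewhere, and $\Phi\cdot O=1$.

**Lemma 4.2.** *Suppose that $S$ is a K3 surface and $C$ has type $(2,3,7)$. Then $S$ has a Weierstrass equation $y^2=x^3+a(t)x+b(t)$ with the following properties.*

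1. $g^*(t,x,y)=(\zeta^{-6}t,\ \zeta^{-14}x,\ \zeta^{-21}y)$.
2. *The divisors $\operatorname{div}(t)+\Phi$, $\operatorname{div}(x)+14Q$ and $\operatorname{div}(y)+21Q$ are effective.*
3. *$N\ne13$. If $N=11$, the equation can be taken to be $y^2=x^3+tx+t^7$. If $N=42$, it can be taken to be $y^2=x^3+t^7+1$.*

*Proof.* The pencil $|\Phi|$ is an elliptic fibration with section $O$, and $G$ preserves $\Phi$ and $O$. Choose a coordinate $t$ on the base so that $\Phi$ lies over $\infty$ and $g^*t=\lambda t$ for a constant $\lambda$. Take a minimal Weierstrass equation over $\mathbb C[t]$ with zero section $O$. Since $S$ is a K3 surface with a $\mathrm{II}^*$ fibre at infinity, $\deg a\le4$ and $\deg b=7$.

(1) By uniqueness of the minimal Weierstrass form, $g^*(x,y)=(c^2x,c^3y)$ for some $c\in\mathbb C^*$. The leading term of $b$ gives $\lambda^7=c^6$. The form $\omega$ is proportional to $dt\wedge dx/y$, so $\zeta=\lambda/c$. Hence $\lambda=\zeta^{-6}$ and $c=\zeta^{-7}$.

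(2) The assertion for $t$ is clear. In the coordinates $(t^{-1},t^{-4}x,t^{-6}y)$, the Weierstrass model has an $E_8$ point at the origin. Its central curve $C_0$ is extracted by the blow-up with weights $(6,10,15)$. So $x$ and $y$ have poles of orders $14$ and $21$ along $C_0$.

These functions are regular outside $C$. Therefore $\operatorname{div}(x)+14Q$ and $\operatorname{div}(y)+21Q$ have nonnegative coefficients outside the arms. They are orthogonal to all curves in the arms, so they are effective by the negativity lemma.

(3) By (1), the monomial $t^ix$ can occur in the equation only if $N\mid28-6i$. The monomial $t^i$ can occur only if $N\mid42-6i$. Minimality at $t=0$ requires that some $t^ix$ with $i\le4$, or some $t^i$ with $i\le6$, occurs. The corresponding numbers are
$$28,22,16,10,4\qquad\text{and}\qquad42,36,30,24,18,12,6.$$
None is divisible by $13$. For $N=11$ only $tx$ is allowed, and for $N=42$ only the constant term. Rescaling $t,x,y$ gives the stated equations. ∎

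## 5. Proof of Theorem B

Passing to the log canonical model, we may assume that $K_X+B$ is ample.

**The klt case.** Suppose that $v\le1/1806^2$. By (3.1) and $N\le66$,
$$w\le\frac{66\cdot67^2}{1806^2}<\frac16.$$
So Proposition 4.1 applies, with $\ell=3$. It gives $\rho\ge8$. By (3.4), $\varphi(N)\le14$, and hence $N\le42$. Now (3.1) gives
$$v\ge\frac{\delta}{N(N+1)^2}\ge\frac1{42\cdot42\cdot43^2}=\frac1{1806^2}.$$
This proves the inequality. Equality forces $N=42$ and the type $(2,3,7)$.

Assume that equality holds. Since $(S,Q)$ is lc and $K_S=0$, we have $\operatorname{mult}_F\mu^*Q\le A(F)$ for all $F$. By Lemma 3.1(2) and (3.2), $\mu^*Q/43\le M$. Both divisors have self-intersection $1/(42\cdot43^2)$, so they are equal by Lemma 2.1.

By Lemma 4.2, the triple $(S,G,Q)$ is unique up to isomorphism. This triple determines $(X,B)$:

* $\hat X$ is the ample model of $Q$, and $X=\hat X/G$;
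* $D$ is determined by $M=\mu^*Q/43$;
* $s=\omega^{42}$ is determined up to a scalar, and $B=D-\frac1{42}\operatorname{div}(s)$.

So there is at most one extremal klt pair. The pair (1.1) is one.

**The non-klt case.** Take a $\mathbb Q$-factorial dlt modification $(X',B')$. Then $\lfloor B'\rfloor\ne0$. For large $n$, the pair $(X',B'-\frac1n\lfloor B'\rfloor)$ is klt and of general type, with standard coefficients. Its volume is strictly smaller than that of $(X,B)$, by Lemma 2.1 applied to the positive part of its log canonical divisor. The klt case therefore gives $\operatorname{vol}(K_X+B)>1/1806^2$. ∎

## 6. Two refinements when $B=0$

In this section $X$ is klt, $K_X$ is ample and $B=0$. We keep the notation of Sections 3 and 4.

Let $\Gamma_0\subset S$ be the union of the curves that are fixed pointwise by some nontrivial element of $G$. By Lemma 3.1(3), $\Gamma_0\subset C\cup Z$. This allows us to replace $\varphi(N)$ by $N-1$ in the Hodge-theoretic estimate.

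**Proposition 6.1.** *Suppose that $N\ge3$ and $H^1(S,\mathbb C)_{(1)}=0$. Let $\Gamma$ be a $G$-invariant curve, possibly empty, with $\Gamma_0\subset\Gamma\subset C\cup Z$. Assume that every irreducible component of $\Gamma$ has nontrivial stabilizer in $G$. Then*
$$(N-1)\,p_g\le b_2-\max\{1,\operatorname{rank}\Gamma\}.$$

*Proof.* Use cohomology with complex coefficients. Put $U=S\setminus\Gamma$, and let $I$ be the image of $H^2(S)\to H^2(U)$. The kernel of this map is spanned by the classes of the components of $\Gamma$. We claim that
$$\dim I_{(j)}\ge p_g\qquad\text{for all }j\ne0.\tag{6.1}$$
This implies the proposition, because $\dim I=b_2-\operatorname{rank}\Gamma$ and $H^2(S)$ contains an invariant ample class.

For $j=\pm1$, the claim follows by considering holomorphic two-forms and their conjugates. Now fix $j\ne0,\pm1$.

*Step 1: $H^2(U)_{(j)}=I_{(j)}$.* We use Deligne's mixed Hodge structure on $H^2(U)$ [D]. Its weight two part is $I$. The quotient by $I$ has only the Hodge types $(2,1)$, $(1,2)$ and $(2,2)$. The space $F^2H^2(U)$ is the space of logarithmic two-forms of $U$.

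Such forms restrict to logarithmic two-forms of the open subset $Y\setminus(\Sigma\cup Z)$. By Proposition 3.2(2),
$$F^2H^2(U)_{(j)}=F^2H^2(U)_{(-j)}=0.$$
The first vanishing excludes the types $(2,1)$ and $(2,2)$ from the $j$-th eigenspace. The second excludes the type $(1,2)$, by complex conjugation. This proves Step 1.

*Step 2: comparison of Euler characteristics.* For $k\in\mathbb Z/N$, put
$$\chi_k=\sum_i(-1)^i\dim H^i(U)_{(k)}.$$
The representations are defined over $\mathbb Q$, so by Poincaré duality we may equally use cohomology with compact supports.

For a subgroup $H\subset G$, let $U_H$ be the set of points of $U$ with stabilizer $H$. By additivity, the equivariant Euler characteristic of $U$ is
$$\sum_H\chi_{\rm top}(U_H/G)\,\big[\mathbb C[G/H]\big].$$
For $H\ne1$, the set $U_H$ is finite, since $\Gamma\supset\Gamma_0$. So its coefficient is nonnegative. Every character occurs once in $\mathbb C[G]$, and a faithful character does not occur in $\mathbb C[G/H]$ for $H\ne1$. Therefore
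$$\chi_j\ge\chi_1.$$

*Step 3: $\chi_1\ge p_g$.* Consider the exact sequences
$$H^1(S)\to H^1(U)\to H_2(\Gamma),\qquad H^3(S)\to H^3(U)\to H_0(\Gamma).$$
The terms on the right are permutation representations with nontrivial stabilizers, so they contain no faithful character. The eigenvalue $\zeta$ does not occur on the left, by hypothesis and duality. Thus
$$\chi_1=\dim H^2(U)_{(1)}\ge p_g.$$

Finally, $G$ acts trivially on $H^0(U)$ and $H^4(U)$. Hence
$$\dim I_{(j)}=\dim H^2(U)_{(j)}\ge\chi_j\ge\chi_1\ge p_g,$$
which is (6.1). ∎

The second refinement improves the factor $N+1$ in Lemma 3.1(2).

**Lemma 6.2.** *Suppose that $S$ is a K3 surface and $C$ has type $(\nu_1,\nu_2,\nu_3)$, with the $\nu_i$ distinct. Let $P\ge0$ be a nef $\mathbb Q$-divisor supported on $C$. Suppose that its coefficient is $p_0>0$ on $C_0$ and at most $p_1$ on every other component, where $p_0/2\le p_1\le p_0$. Then*
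$$\mu^*P\le(p_0+Np_1)\,M.$$

*Proof.* The arms have distinct lengths, so $G$ preserves every component of $C$. It fixes three points of $C_0$, and hence fixes $C_0$ pointwise. Since $\omega$ has no zeros on $S$, the number $A(F)$ is the log discrepancy of $F$ with respect to $S$.

By (3.2), it suffices to compare coefficients along an essential component $F$. Let $F$ lie over $E\subset X$. Since $n_E=1$, we have $A_E(s)\ge N+1$.

Suppose first that $A_E(s)\ge N+2$. Then $\operatorname{mult}_FM\ge2A(F)/(N+2)$ by Lemma 3.1(2). Since $(S,C)$ is lc,
$$\operatorname{mult}_F\mu^*P\le p_0A(F)\le(p_0+Np_0/2)\operatorname{mult}_FM,$$
as required.

Now suppose that $A_E(s)=N+1$. Then the ramification index of $F$ is $N$, and
$$A(F)=N+1,\qquad\operatorname{mult}_FM=1.$$
Since $A(F)>1$, the centre of $F$ on $S$ is a point $z\in C$. If $z\notin C_0$, then $\operatorname{mult}_F\mu^*P\le p_1(N+1)\le p_0+Np_1$.

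If $z\in C_0$, choose local parameters $u,u'\in\mathcal O_{S,z}$ such that $C_0=\{u=0\}$ and $C\subset\{uu'=0\}$ near $z$. Averaging $u'$ over $G$ does not change its restriction to $C_0$. It also preserves its vanishing on a second component of $C$ through $z$, if there is one. So we may take $u'$ to be $G$-invariant.

Then $u'\in\mathbb C(X)$, and $\operatorname{ord}_Fu'$ is a positive multiple of $N$. Log canonicity gives $\operatorname{ord}_Fu+\operatorname{ord}_Fu'\le N+1$. Hence $\operatorname{ord}_Fu=1$ and $\operatorname{ord}_Fu'=N$, so $\operatorname{mult}_F\mu^*P\le p_0+Np_1$. ∎

## 7. Proof of Theorem A

For a pair we pass to the log canonical model. For a non-normal stable surface we pass to the normalization, with the conductor as boundary. By (F2), it then suffices to treat a klt surface $X$ with $K_X$ ample and $B=0$.

Assume that
$$v=K_X^2\le\frac1{48983}.$$
We will show that equality holds and that $X\cong X_{438}$. Since $w\ge1/42$ and $42\cdot9\cdot10^2<48983$, inequality (3.1) gives $N\ge10$.

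**Step 1: $N\le22$.** Suppose that $N\ge23$, so that $\varphi(N)\ge8$.

If $H^1(S)_{(1)}=0$, apply Proposition 6.1 with $\Gamma=\Gamma_0$. Together with (3.4), it gives $(N-1)p_g\le9+12p_g$. So $N\le22$, a contradiction.

Otherwise all primitive $N$-th roots of unity occur as eigenvalues on $H^1(S)$. Then $2q\ge\varphi(N)\ge8$. Since $\chi(\mathcal O_S)\ge0$, we have $p_g\ge q-1\ge3$, and so $w\ge1$ by (F1). Moreover, (3.4) with $q\ge4$ gives $\varphi(N)<12$, so $N\le30$. By (3.1), $1/v\le30\cdot31^2=28830$, again a contradiction.

**Step 2: $C$ has type $(2,3,7)$.** By Step 1 and (3.1),
$$w\le\frac{22\cdot23^2}{48983}<\frac14.$$
So $S$ is a K3 surface and $C$ is a tree as in Proposition 4.1.

The cyclic group $G$ permutes the at most four ends of $C$ through a quotient of order at most $4$. Since $N\ge10$, a nontrivial subgroup fixes all the ends, and hence preserves every component of $C$. We may therefore apply Proposition 6.1 with $\Gamma=C\cup\Gamma_0$. With the rank bound of Proposition 4.1, this gives
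$$N\le22-\sum_i(\nu_i-1).\tag{7.1}$$
Combining (7.1) with (3.1) excludes all but two types:

| Type of $C$ | $\delta\ge$ | $N\le$ | $1/v\le$ |
|---|---|---|---|
| $\ell=4$ | $1/6$ | $17$ | $6\cdot17\cdot18^2=33048$ |
| $\ell=3$ and $\delta\ge1/12$ | $1/12$ | $15$ | $12\cdot15\cdot16^2=46080$ |
| $(2,3,\nu)$ with $\nu\ge8$ | $1/24$ | $12$ | $24\cdot12\cdot13^2=48672$ |

The remaining types are $(2,4,5)$ and $(2,3,7)$. For the type $(2,4,5)$, (7.1) gives $N\le14$, and Lemma 6.2 gives $\mu^*Q\le(1+4N/5)M$. Since $Q^2=1/20$ and $M^2=Nv$,
$$1/v\le20N(1+4N/5)^2\le280\cdot(61/5)^2<41676.$$
This is a contradiction, so the type is $(2,3,7)$.

**Step 3: $N=11$.** By (7.1), $10\le N\le13$. Lemma 4.2 excludes $N=13$. If $N$ is even, then $g^{N/2}$ acts by $(t,x,y)\mapsto(t,x,-y)$. It fixes the curve $y=0$ pointwise. This curve is horizontal and distinct from $O$, so it is not contained in $C\cup Z$. This contradicts $\Gamma_0\subset C\cup Z$.

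Thus $N=11$, and $S$ has the equation
$$y^2=x^3+tx+t^7.\tag{7.2}$$

**Step 4: identification of $X$.** Apply Lemma 6.2 to $\Phi$, with $(p_0,p_1)=(6,5)$, and to $Q$, with $(p_0,p_1)=(1,6/7)$. We obtain
$$\mu^*\Phi\le61M,\qquad\mu^*Q\le\tfrac{73}7M.$$
By Lemma 4.2(2), the following divisors on $Y$ are therefore effective:
$$\operatorname{div}(t)+61M,\qquad\operatorname{div}(x)+146M,\qquad\operatorname{div}(y)+219M.\tag{7.3}$$
By Lemma 4.2(1), the pluricanonical forms
$$z_0=\omega^{11},\qquad z_1=t\,\omega^{61},\qquad z_2=x\,\omega^{146},\qquad z_3=y\,\omega^{219}$$
are $G$-invariant, so they descend to $X$.

If $h\omega^m$ is an invariant form, then $(h\omega^m)^{11}=h^{11}s^m$. So its divisor on $X$ pulls back to $\operatorname{div}(h)+mM$. By (7.3), the $z_i$ belong to the canonical ring $\bigoplus_mR_m$. Multiplying (7.2) by $\omega^{438}$ gives
$$z_3^2=z_2^3+z_0^{21}z_1z_2+z_0z_1^7.\tag{7.4}$$

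The singular locus of the affine cone (7.4) meets the hyperplane $z_0=0$ only at the origin. It therefore has dimension at most one, and the cone is normal and irreducible.

Regard $\omega$ as an indeterminate over $L$. The field $L(\omega)$ is generated over $\mathbb C(z_0,\dots,z_3)$ by $\omega=z_0^{1/11}$. Hence $\mathbb C(z_0,\dots,z_3)=L(\omega)^G$. It follows that the $z_i$ generate a subring of the canonical ring isomorphic to the coordinate ring of $X_{438}$, and that they define a birational map $X\dashrightarrow X_{438}$.

Take a common resolution of $X$ and $X_{438}$. On it, let $P'$ and $P$ be the pullbacks of $\frac1{11}\operatorname{div}(z_0)$ from $X$ and from $X_{438}$, respectively. Both are nef and big. The inclusion of graded rings, taken in a sufficiently divisible degree, gives $P\le P'$. By Lemma 2.1,
$$v=P'^2\ge P^2=\frac{438}{11\cdot61\cdot146\cdot219}=\frac1{48983}.$$
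So equality holds, and $P=P'$. The normal surfaces $X$ and $X_{438}$ are then ample models of the same divisor, and hence are isomorphic.

Conversely, a klt stable surface of volume $1/48983$ exists by [AL]. By what we have just proved, it is $X_{438}$. ∎

## 8. Proof of Theorem C

Put $v_1=1/42$ and $v_2=1/1806^2$. These are the minimal volumes of lc pairs of general type with standard coefficients in dimensions $1$ and $2$. The first value is classical, and the second is Theorem B.

**Proposition 8.1.** *Let $(X,B)$ be a projective lc pair of dimension $d\in\{2,3\}$, with standard coefficients and $K_X+B$ big. If $H^0(X,NK_X+\lfloor NB\rfloor)\ne0$ for some $N\ge1$, then*
$$\operatorname{vol}(K_X+B)\ge\frac{v_{d-1}}{N(N+1)^d}.$$

*Proof.* Choose a nonzero section $s$, and define $D$ by (2.2). Pass to a log resolution, taking as boundary the strict transform of $B$ plus the reduced exceptional divisor. This does not change the spaces $R_m$. So we may assume that $X$ is smooth and $B+D$ has simple normal crossing support.

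Let $B'$ be obtained from $B$ by raising the coefficient of every component of $D$ to $1$. Then $(X,B')$ is lc with standard coefficients, and
$$K_X+B'\sim_{\mathbb Q}D':=\sum_{d_E>0}\frac{A_E(s)}N\,E.$$
By (2.3), $D\le D'\le(N+1)D$.

The log canonical model $(\bar X,\bar B)$ of $(X,B')$ exists, by the minimal model program and log abundance in dimension at most three [KMM]. Its ample divisor $P=K_{\bar X}+\bar B$ is $\mathbb Q$-linearly equivalent to the pushforward of $D'$. So some component $E$ of $D'$ survives on $\bar X$. It has coefficient $1$ in $\bar B$ and coefficient at least $1/N$ in $D'$.

By adjunction, the restriction of $P$ to the normalization of $E$ is the log canonical divisor of an lc pair with standard coefficients. Therefore
$$(N+1)^d\operatorname{vol}(K_X+B)\ge\operatorname{vol}(D')=P^d\ge\frac1N\,P^{d-1}\cdot E\ge\frac{v_{d-1}}N.\qquad∎$$

Taking $d=3$ and $N=1$ gives the inequality of Theorem C. For sharpness, consider
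$$X=\{x_0^{1806}+x_1^{43}+x_2^7+x_3^3+x_4^2=0\}\subset\mathbb P(1,42,258,602,903),$$
and let $H\subset X$ be the divisor $x_0=0$. The hypersurface $X$ is well formed, and $X$ and $H$ are quasi-smooth. So $(X,\frac12H)$ is klt. The weights sum to $1806$, so $K_X\sim0$ and $h^0(K_X)=1$. Finally,
$$\big(K_X+\tfrac12H\big)^3=\frac18\cdot\frac{1806}{42\cdot258\cdot602\cdot903}=\frac1{8\cdot1806^2}.\qquad∎$$
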